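\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}^{N-1}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Epitaxially strained films in any dimension]{Strong existence and partial regularity\\ for epitaxially strained films in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak minimizers of the energy of an epitaxially strained, linearly elastic film are strong minimizers in every dimension: the free surface, together with its vertical cuts, is essentially closed. Moreover, the profile is $C^1$ outside a closed Lebesgue-negligible set, and smooth there wherever it is away from the height constraints. Regularity results for this model were available for two-dimensional films. The constraint that the film be a subgraph forbids the competitors used for the Griffith functional. We recover the contradiction-compactness argument of that theory from a Korn--Poincar\'e inequality, with no exceptional set, which follows from a one-sided minimality property of the free surface.
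\end{abstract}

\maketitle

\section{Introduction}

A crystalline film grown on a substrate with a different lattice spacing is strained, and it can release elastic energy by corrugating its surface. Let $\omega\subset\R^{N-1}$ be a bounded Lipschitz domain, let $h\colon\omega\to[0,M]$ be the profile of the film, and let $\Omega_h:=\{(x',x_N)\in\omega\times\R\colon x_N<h(x')\}$. Equilibria minimize the sum of the linearized elastic energy and the area of the graph of $h$. The volume of the film is prescribed, and so is the displacement $u$ in the substrate $\{x_N<0\}$. Along a minimizing sequence, narrow grooves may collapse to \emph{vertical cuts}, whose two faces both carry surface energy. This leads to the functional
\begin{equation}\label{eq:G}
G(u,h):=\int_{\Omega_h\cap\{x_N>0\}}\C e(u):e(u)\,dx+\HH\big(\partial^*\Omega_h\cap(\omega\times\R)\big)+2\HH(\Sigma_{u,h}),
\end{equation}
where $h\in BV$, $u\in GSBD^2$, and the cuts $\Sigma_{u,h}$ are obtained by prolonging the jump set of $u$ upwards until it leaves the film. This is a \emph{weak formulation}: nothing in it prevents the cuts or the free surface from being dense in an open set. In the \emph{strong formulation}, $h$ is lower semicontinuous, $u$ is a Sobolev function in the open set $\Omega_h$, and the whole topological boundary of $\Omega_h$ is charged.

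For $N=2$ the problem is well understood. {\sc Bonnetier and Chambolle} \cite{BC} proved strong existence, using that the graph is a connected curve of finite length. {\sc Fonseca, Fusco, Leoni, and Morini} \cite{FFLM} proved regularity away from finitely many cusps and cuts, building on an idea of {\sc Chambolle and Larsen} \cite{CL}; see also \cite{FM}. For $N\ge3$, weak minimizers were obtained by {\sc Chambolle and Solci} \cite{CS} for a scalar displacement, and by {\sc Crismale and Friedrich} \cite{CF} in linear elasticity. The stability of smooth critical profiles is studied in \cite{Bon}. To our knowledge, it has remained open whether weak minimizers are strong, or have any regularity, when $N\geq3$. This includes the physical case $N=3$.

We answer both questions. Theorem \ref{thm:closed} states that weak minimizers are strong in every dimension. Theorem \ref{thm:reg} states that the profile is regular on an open set of full measure.

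The closest results concern problems without the graph constraint. Following {\sc De Giorgi, Carriero, and Leaci} \cite{DCL}, essential closedness was proved for Griffith minimizers in \cite{CFI,CCI}, and for crystals with free boundaries and cracks by {\sc Kholmatov and Piovano} \cite{KP}. More recently, Griffith cracks were shown to be uniformly rectifiable \cite{Lab}, and in the plane the geometry of their complement was used to control the full gradient \cite{LLL}. This theory rests on competitors which cut a ball, or a small exceptional set, out of the body. For a film such competitors are not admissible. A horizontal crack has infinite energy, a vertical one must be prolonged to the top of the film, and a hole can only be filled starting from its bottom.

Our starting point is the work of {\sc Friedrich, Labourie, and Stinson} \cite{FLS}. They show that the contradiction-compactness proof of energy decay needs only coarse information on the surface energy. It also tolerates a geometric constraint on competitors, as long as the constraint can be restored by a surface whose area is superlinear in that of the crack. We follow this scheme. The coarse information that we retain is one inequality for the surface measure $\mu$ of a minimizer,
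\begin{equation}\label{eq:sub}
\int\varphi\,d\mu\le\int_{\Omega_h}\big(|\nabla\varphi|+\Lambda\varphi\big)\,dx\qquad\text{for all Lipschitz $\varphi\ge0$ with compact support.}
\end{equation}
It is a weak upper bound for the mean curvature, and it takes the place of the interior ball condition of \cite{CL,FFLM}. The main new point is that \eqref{eq:sub} implies a Korn--Poincar\'e inequality on the \emph{whole} film. Since cuts are counted twice, each rigid piece of a limit configuration inherits \eqref{eq:sub}, and therefore cannot be small. With no exceptional set to remove, the energy decay follows from the Euler--Lagrange equation alone. We then eliminate cuts and holes of low density by filling entire vertical columns, which we close off at a superlinear cost.

Section \ref{sec:main} contains the main results. Essential closedness is proved in Section \ref{sec:closed} and partial regularity in Section \ref{sec:reg}. Both depend on the Korn--Poincar\'e inequality, whose proof is postponed to Section \ref{sec:korn}. Inequality \eqref{eq:sub} is derived in Appendix \ref{sec:app}.

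\section{Main results}\label{sec:main}

\subsection{Notation}
Let $N\ge2$ and $U:=\omega\times\R$. We write $B(x,r)$ for open balls of $\R^N$, $B_r:=B(0,r)$, and $D(x',r)$ for open balls of $\R^{N-1}$. For a set $F$ of finite perimeter, $\partial^*F$ is its reduced boundary in $U$, $\nu_F$ its outer normal, and $P(F;A):=\HH(\partial^*F\cap A)$. The sets of points of density one and zero are $F^{(1)}$ and $F^{(0)}$. If $F$ is a subgraph, then $F^{(1)}$ is stable under downward translations. We refer to \cite{AFP} for $BV$ and to \cite{DM} for $GSBD^2$. The symmetric gradient of $v$ is $e(v)$, and $J_v$ is its approximate jump set. The constant tensor $\C$ is symmetric and positive definite on symmetric matrices. A \emph{rigid motion} is an affine map with skew-symmetric gradient. We often use the following elementary fact:
\begin{equation}\label{eq:affine}
\text{if $a$ is affine and }|\{|a|\le t\}\cap B(x,r)|\ge cr^N,\text{ then }|a|\le C(c)\,t\text{ in }B(x,r).
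\end{equation}
We also need the compactness theorem of {\sc Chambolle and Crismale} \cite[Theorem 1.1]{CC}. Its last assertion is \cite[Theorem 11.3]{DM}.

\begin{theorem}\label{thm:CC}
Let $B$ be a ball and let $v_j\in GSBD^2(B)$ have $\|e(v_j)\|_{L^2}+\HH(J_{v_j})$ bounded. Along a subsequence, there are a Caccioppoli partition $(P_i)_i$ of $B$, rigid motions $a^i_j$, and $v\in GSBD^2(B)$ such that $v_j-a_j^i\to v$ a.e.\ in $P_i$, $|a^i_j-a^l_j|\to\infty$ a.e.\ for $i\ne l$, and $e(v_j)\rightharpoonup e(v)$ in $L^2$. If $(v_j)$ is bounded in $L^2$, one can take $v_j\to v$ a.e., and $\HH(J_v\cap A)\le\liminf_j\HH(J_{v_j}\cap A)$ for all open $A\subset B$.
\end{theorem}

\subsection{Weak minimizers and strong existence}
Fix $M>0$, a volume $m\in(0,M|\omega|)$, and a Lipschitz map $u_0\colon\omega\to\R^N$, regarded as a map on $U$ independent of $x_N$. A lattice mismatch $e_0$ corresponds to $u_0(x')=e_0(x',0)$.

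\begin{definition}[Weak minimizers]
A pair $(v,g)$ is \emph{admissible} if $g\in BV(\omega;[0,M])$, $v\colon U\to\R^N$ belongs to $GSBD^2(\omega\times(-1,M+1))$, $v=u_0$ in $\{x_N<0\}$, and $v=0$ outside $\Omega_g$. Its set of cuts is
\[
\Sigma_{v,g}:=\{x+se_N\colon x\in J_v,\ s\ge0\}\cap\Omega_g^{(1)}.
\]
A \emph{weak minimizer} is a minimizer of \eqref{eq:G} among admissible pairs with $\int_\omega g=m$.
\end{definition}

This is the relaxed problem of \cite{CF}, where the existence of weak minimizers is proved (for uniformly star-shaped $\omega$). A \emph{strong pair} $(v,g)$ consists of a lower semicontinuous $g\colon\omega\to[0,M]$ and a continuous $v\in H^1_{\rm loc}(\Omega_g;\R^N)$ with $v=u_0$ in $\{x_N<0\}$. Its energy is
\[
G_{\rm s}(v,g):=\int_{\Omega_g\cap\{x_N>0\}}\C e(v):e(v)\,dx+\int_{\partial\Omega_g\cap U}\big(1+\chi_{\Omega_g^{(1)}}\big)\,d\HH .
\]
A strong pair of finite energy, extended by zero, is admissible by slicing. Its cuts lie in $\partial\Omega_g\cap\Omega_g^{(1)}$, so that $G\le G_{\rm s}$.

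\begin{theorem}[Strong existence]\label{thm:closed}
Let $(u,h)$ be a weak minimizer and $\Gamma:=\partial^*\Omega_h\cup\Sigma_{u,h}$. Then
\[
\HH\big((\overline\Gamma\cap U)\setminus\Gamma\big)=0 .
\]
Moreover, $h$ has a lower semicontinuous representative $h_*$ such that $\partial\Omega_{h_*}\cap U=\overline\Gamma\cap U$, and $u$ is continuous in $\Omega_{h_*}$ and smooth in $\Omega_{h_*}\cap\{x_N>0\}$. The pair $(u,h_*)$ minimizes $G_{\rm s}$ among strong pairs of volume $m$, and $G_{\rm s}(u,h_*)=G(u,h)$.
\end{theorem}

\subsection{Regularity of the profile}

\begin{theorem}[Partial regularity]\label{thm:reg}
Let $(u,h)$ be a weak minimizer. There is an open set $\omega_{\rm reg}\subset\omega$ with $|\omega\setminus\omega_{\rm reg}|=0$ such that $h_*\in C^1(\omega_{\rm reg})$ and $\overline\Gamma\cap(\omega_{\rm reg}\times\R)$ is the graph of $h_*$ over $\omega_{\rm reg}$. On $\omega_{\rm reg}\cap\{0<h_*<M\}$, the profile is $C^\infty$, $u$ is $C^\infty$ up to the graph, and
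\begin{equation}\label{eq:EL}
-\operatorname{div}\frac{\nabla h_*}{\sqrt{1+|\nabla h_*|^2}}+\big(\C e(u):e(u)\big)(\cdot,h_*)=\mathrm{const}.
\end{equation}
\end{theorem}

\begin{remark}[Scope]
We do not prove that vertical walls and cuts are smooth, nor that the lower density bound for $\Gamma$ holds at a uniform scale. On these parts, filling a groove is not a local operation. We also say nothing about the lateral boundary $\partial\omega\times\R$. Except for the adjustment of the volume in Appendix \ref{sec:app}, all arguments are local in $x'$, and they apply equally to periodic films.
\end{remark}

\section{Essential closedness of the free surface}\label{sec:closed}

From now on a weak minimizer $(u,h)$ is fixed. Constants may depend on it, but not on the balls under consideration. We set $E:=\Omega_h$, $\Sigma:=\Sigma_{u,h}$, $w:=(u-u_0)\chi_E$, and
\[
\mu:=\HH|_{\partial^*E}+2\HH|_\Sigma,\qquad K:=\operatorname{spt}\mu\subset\omega\times[0,M],
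\]
the support being taken in $U$. Note that $w=0$ in the substrate.

\subsection{Decay of the elastic energy}
The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:sub}
There is $\Lambda\ge1$ such that \eqref{eq:sub} holds in $U$ and, for every admissible pair $(v,g)$,
\begin{equation}\label{eq:pen}
G(u,h)\le G(v,g)+\Lambda\Big(m-\int_\omega g\Big)^+.
\end{equation}
\end{lemma}

We call a ball $B(x,r)$ \emph{small} if it is contained in $U$ and $\Lambda r\le1$. For such a ball, let $f(\rho):=|E\cap B(x,\rho)|$. Letting $\varphi\to\chi_{B(x,\rho)}$ in \eqref{eq:sub} gives $\mu(B(x,\rho))\le f'(\rho)+\Lambda f(\rho)$ for a.e.\ $\rho<r$. The isoperimetric inequality for $E\cap B(x,\rho)$ then gives $(N-1)|B_1|^{1/N}f^{1-1/N}\le2f'$. Hence, for small balls,
\begin{equation}\label{eq:dens}
\mu(B(x,r))\le Cr^{N-1},\qquad |E\cap B(x,r)|\ge|B_{r/4}|\ \text{ if $f>0$ on $(0,r)$.}
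\end{equation}
The second estimate applies in particular to all $x\in K$.

In a ball disjoint from $K$, $\chi_E$ is a.e.\ constant. If it equals one, then $J_u$ is negligible in the ball. So $u$ is locally $H^1$ there, and it solves $\operatorname{div}\C e(u)=0$ in $\{x_N>0\}$ with Lipschitz data on $\{x_N=0\}$. By elliptic regularity, $u$ is continuous in $U\setminus K$ and smooth in $(U\setminus K)\cap\{x_N>0\}$. In particular, $J_u\subset K$.

We measure the elastic energy by
\[
\EE(x,r):=r^{1-N}\int_{B(x,r)}|e(w)|^2\,dx+r,\qquad L(x,r):=\big(r\,\EE(x,r)\big)^{1/2}.
\]
If $H$ is either $\R^N$ or a half-space $H_{x,\nu}:=\{z\colon(z-x)\cdot\nu<0\}$, we set
\[
\beta_H(x,r):=\frac{|(E\triangle H)\cap B(x,r)|}{r^N}+\frac{\big(\mu(B(x,r))-\HH(\partial H\cap B(x,r))\big)^+}{r^{N-1}},\qquad\theta:=\beta_{\R^N}.
\]
Thus $\theta$ is small when the ball contains little void and little free surface. The following result is proved in Section \ref{sec:korn}.

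\begin{proposition}[Korn--Poincar\'e inequality]\label{prop:korn}
Let $q:=2+2/N$. There are $\eps_0>0$ and $C\ge1$ such that for every small ball $B(x,r)$ one can find rigid motions $a_1,\dots,a_n$, $n\le8^N$, with
\[
r^{-N}\int_{E\cap B(x,r/4)}\min_i|w-a_i|^q\,dy\le CL(x,r)^q .
\]
In particular, $w\in L^q_{\rm loc}(U)$. If $\beta_H(x,r)\le\eps_0$ for some $H$ as above, one can take $n=1$. If in addition $x_N\le r/5$, one can take $a_1=0$.
\end{proposition}

\begin{proposition}[Decay estimate]\label{prop:decay}
There is $C_*\ge1$ such that for each $\tau\in(0,1/32)$ there is $\eps_\tau\in(0,\eps_0)$ with the following property. Let $B(x,r)$ be small, $x_N\ge0$, and $\beta_H(x,r)\le\eps_\tau$, where
\[
\text{\rm(a) }H=\R^N,\quad\text{or}\quad\text{\rm(b) }H=H_{x,\nu}\text{ and }x_N\ge r,\quad\text{or}\quad\text{\rm(c) }H=H_{x,e_N}\text{ and }x_N\le\eps_\tau r.
\]
Then $\EE(x,\tau r)\le C_*\tau\,\EE(x,r)+r/\eps_\tau$.
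\end{proposition}

Suppose that $C_*\tau\le1/8$ and that the proposition applies at the radii $r,\tau r,\dots,\tau^{j-1}r$. Since $r\le\EE(x,r)$, iteration gives
\begin{equation}\label{eq:iter}
\EE(x,\tau^jr)\le C_\tau4^{-j}\EE(x,r).
\end{equation}
We first use the decay estimate to prove Theorem \ref{thm:closed}, and return to its proof in Subsection \ref{sec:decay}.

\subsection{Filling vertical columns}
A competitor that heals the film in a ball must also heal everything below it. The first lemma shows that the geometry does not deteriorate on the way down.

\begin{lemma}\label{lem:down}
If $B(x,r)$ is small and $s\ge0$, then $\theta(x-se_N,r/2)\le C\theta(x,r)$.
\end{lemma}

\begin{proof}
Let $V:=(U\setminus E)-se_N$, which contains $U\setminus E$, and let $B':=B(x-se_N,r)$. Then $r^{-1}|V\cap B'|+P(V;B')\le\theta(x,r)r^{N-1}$. This bounds the volume term. No point of $\partial^*E$ lies in $V^{(0)}$, and $z\in\Sigma\cap V^{(0)}$ implies $z+se_N\in\Sigma$. Hence $\mu(B'\cap V^{(0)})\le\mu(B(x,r))$.

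Let $\eta\in C_c^\infty(B';[0,1])$ equal one on the concentric ball of radius $r/2$, with $|\nabla\eta|\le C/r$. Apply \eqref{eq:sub} to the product of $\eta$ with a radial mollification of $\chi_V$. In the limit,
\[
\frac12\int_{V^{(1)}\cup\partial^*V}\eta\,d\mu\le P(V;B')+Cr^{-1}|V\cap B'|.
\]
Since $\HH$-a.e.\ point belongs to $V^{(0)}\cup V^{(1)}\cup\partial^*V$, the lemma follows.
\end{proof}

\begin{lemma}[Competitors]\label{lem:comp}
Let $Z=\overline D\times[z_0,z_1]\subset U$, where $D$ is a ball of $\R^{N-1}$, and assume that $K$ does not meet $\overline D\times(-\infty,z_0)$. Let $B(p_i,R)$, $1\le i\le n$, be small balls whose centers are at mutual distance at least $R/20$, with $Z\subset\bigcup_iB(p_i,R/6)$. Assume either that $n=1$ and $\beta_H(p_1,R)\le\eps_0$ for some $H$, or that all $\theta(p_i,R)$ are below a suitable positive constant. Then for each $g\in BV(\omega;[0,M])$ with $\Omega_g\triangle E\subset Z$ up to a null set,
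\[
\mu(Z)\le P(\Omega_g;Z)+CR^{N-1}\sum_i\EE(p_i,R).
\]
\end{lemma}

\begin{proof}
Let $a_i$ be the rigid motion given by Proposition \ref{prop:korn} in $B(p_i,R)$, with $a_i=0$ if $B(p_i,R/5)$ meets the substrate. Take $\psi_i\in C_c^\infty(B(p_i,R/5);[0,1])$ with $\{\psi_i=1\}=\overline{B(p_i,R/6)}$ and $|\nabla\psi_i|\le C/R$. Set $\phi_i:=\psi_i\prod_{l<i}(1-\psi_l)$ and $\phi:=\sum_i\phi_i$. Then $\phi=1$ near $Z$. Define
\[
v:=\Big(u_0+(1-\phi)w+\sum_i\phi_ia_i\Big)\chi_{\Omega_g}.
\]
On $E\cap\Omega_g$ we have $e(v-u_0)=(1-\phi)e(w)+\sum_i\nabla\phi_i\odot(a_i-w)$, where $\odot$ is the symmetrized tensor product. On $Z\cap\Omega_g\cap\operatorname{spt}\phi_l$ we have $e(v-u_0)=\sum_i\nabla\phi_i\odot(a_i-a_l)$. If the supports of $\phi_i$ and $\phi_l$ meet and $i\neq l$, then $E\cap B(p_i,R/4)\cap B(p_l,R/4)$ has measure at least $cR^N$, because $\theta$ is small. Proposition \ref{prop:korn} and \eqref{eq:affine} then give $|a_i-a_l|\le C(L(p_i,R)+L(p_l,R))$ on these supports. Consequently $(v,g)$ is admissible, and its elastic energy exceeds that of $u$ by at most $CR^{N-1}\sum_i\EE(p_i,R)$. The same quantity bounds $\Lambda|Z|$.

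We claim that $\Sigma_{v,g}\subset\Sigma\setminus Z$. Let $x\in\Sigma_{v,g}$ lie on the upward half-line issued from $y\in J_v$. Then $y\in\Omega_g^{(1)}$. At the points where $\phi=1$, the function $1-\phi$ vanishes to infinite order, so $(1-\phi)w$ has approximate limit zero since $w\in L^2_{\rm loc}$. Therefore $\phi(y)<1$. It follows that $y\notin Z$ and $y\in J_u\subset K$. By assumption $y$ is not below $Z$, so the half-line misses $Z$. Hence $E$ and $\Omega_g$ coincide near $x$, and $x\in\Sigma\setminus Z$. We conclude by \eqref{eq:pen}.
\end{proof}

The lowest height reached by $K$ in a vertical cylinder is denoted by
\[
b(x',r):=\inf\{y_N\colon y\in K,\ y'\in D(x',r)\}.
\]
Below this height the cylinder is contained in $E$, up to a null set. The next result says that, where density and energy are small, the depth of $K$ drops by an arbitrarily large factor when we pass to a thinner cylinder.

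\begin{proposition}\label{prop:clear}
For each $\eta\in(0,1)$ there is $\eps>0$ with the following property. Let $B(x,r)$ be small, $x_N\ge0$, $d\ge r$, and $b(x',r)\ge x_N-d$. Set $z_0:=(x_N-d)^+$. If $\theta(x,r)\le\eps$ and $\EE((x',z),r)\le\eps$ for all $z\in[z_0,x_N]$, then
\[
b(x',r/8)\ge x_N+r/8-\eta d .
\]
\end{proposition}

\begin{proof}
Fix $\tau\le1/100$ with $C_*\tau\le1/8$. We will choose $\gamma>0$ small, and then $\eps$ depending on $\gamma$ and $\eta$. Fix $y'\in D(x',r/8)$ and abbreviate $\theta(z,s):=\theta((y',z),s)$ and $\EE(z,s):=\EE((y',z),s)$. Let
\[
s_j:=\tau^j\eta r/16,\qquad\ell_j:=2^{-j-1}\eta d,\qquad t_0:=x_N+r/8,\qquad t_{j+1}:=t_j-\ell_j .
\]
Note that $8s_j\le\ell_j$. We prove by induction that
\begin{equation}\label{eq:ind}
\int_{-\infty}^{t_j}\theta(z,2s_j)\,dz\le\gamma\ell_j .
\end{equation}

\textit{Step 1 (Initialization).} For $z\le t_0$, the ball $B((y',z),2s_0)$ lies in $B((x',\min\{z,x_N\}),r/2)$. By Lemma \ref{lem:down}, $\theta(z,2s_0)\le C_\eta\eps$. Moreover, $\theta(z,2s_0)=0$ for $z<x_N-d-r/8$. This gives \eqref{eq:ind} for $j=0$ if $\eps$ is small. The same inclusion shows that $\EE(z,s_0)\le C_\eta\eps$ for $z\in[z_0,t_0]$.

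\textit{Step 2 (Estimates along the column).} Assume \eqref{eq:ind} up to the index $j$. Put $s:=s_j$ and $t:=t_j-\ell_j/2$. There is $z\in(t,t_j)$ with $\theta(z,2s)\le2\gamma$. By Lemma \ref{lem:down},
\begin{equation}\label{eq:col}
\theta(z,s_j)\le C\gamma\qquad\text{for all }z\le t_j-\ell_j/2 .
\end{equation}
In particular $t\le M$. Estimate \eqref{eq:col} also holds for the previous indices, so for small $\gamma$ we get from \eqref{eq:iter} that
\begin{equation}\label{eq:colE}
\EE(z,s)\le C_\eta4^{-j}\eps\qquad\text{for }z\in[z_0,t].
\end{equation}
For $z\le t$, the relative isoperimetric inequality and \eqref{eq:col} yield
\[
s^{-N}|B((y',z),s)\setminus E|\le C\theta(z,s)^{\frac N{N-1}}\le C\gamma^{\frac1{N-1}}\theta(z,2s).
\]
Integrating in $z$ and using \eqref{eq:ind}, we obtain
\begin{equation}\label{eq:void}
V:=\big|\big(D(y',s/2)\times(-\infty,t)\big)\setminus E\big|\le C\gamma^{\frac N{N-1}}\ell_js^{N-1}.
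\end{equation}

\textit{Step 3 (Filling).} If $t\le z_0$, the integrand in \eqref{eq:ind} vanishes for the index $j+1$. Assume then that $t>z_0$. By the coarea formula, there is $\rho\in(s/20,s/10)$ such that $T:=D(y',\rho)\times(-\infty,t-s+\rho)$ satisfies $\HH(\partial T\setminus E^{(1)})\le20V/s$. We apply Lemma \ref{lem:comp} with
\[
\Omega_g=E\cup T,\qquad Z=\overline{D(y',\rho)}\times[z_0,t],\qquad R=s,
\]
and with the centers $(y',t-is/20)$, $i\ge0$, which belong to $Z$. There are at most $Cd/s$ of them. Since $P(\Omega_g;Z)\le\mu(Z\setminus T)+\HH(\partial T\setminus E^{(1)})$ and $\mu(T\setminus Z)=0$, we find by \eqref{eq:colE} that
\[
\mu(T)\le20V/s+C_\eta4^{-j}\eps\,d\,s^{N-2}.
\]
For $z\le t_{j+1}$ the ball $B((y',z),2\tau s)$ lies in $T$. Fubini's theorem and \eqref{eq:void} give
\[
\int_{-\infty}^{t_{j+1}}\theta(z,2s_{j+1})\,dz\le C\big(s^{2-N}\mu(T)+s^{1-N}V\big)\le C\gamma^{\frac N{N-1}}\ell_j+C_\eta4^{-j}\eps d .
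\]
This is at most $\gamma\ell_{j+1}$ if first $\gamma$ and then $\eps$ are small enough. The induction is complete.

\textit{Step 4 (Conclusion).} By \eqref{eq:col}, at every point $y$ of $D(x',r/8)\times(-\infty,t_0-\eta d)$ we have $\limsup_{\rho\to0}\rho^{1-N}\mu(B(y,\rho))\le C\tau^{1-N}\gamma$. At $\mu$-a.e.\ point, this upper limit is bounded below by a positive dimensional constant \cite[(2.43)]{AFP}. For small $\gamma$, the cylinder is therefore $\mu$-negligible.
\end{proof}

\begin{corollary}\label{cor:below}
Let $x\in\omega\times[0,M]$ and $a\ge0$. Assume that $\EE(x,r)\to0$ and $\theta(x-are_N,r)\to0$ as $r\to0$. Then, with $r_j:=8^{-j}$, we have $b(x',r_{j+1})>x_N-ar_j$ for all large $j$.
\end{corollary}

\begin{proof}
If $x_N=0$ and $a>0$, there is nothing to prove, so we may assume $x_N-ar\ge0$ for small $r$. Let $\EE^*(r):=\sup_{0\le z\le x_N}\EE((x',z),r)$ and fix $\tau$ as before. For $z\le x_N-ar$ and $r$ small, Lemma \ref{lem:down} allows us to apply Proposition \ref{prop:decay} in $B((x',z),r/2)$. For the other values of $z$, this ball lies in $B(x,(a+1)r)$. Thus
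\[
\EE^*(\tau r/2)\le\tfrac18\EE^*(r/2)+Cr+C\EE(x,(a+1)r),
\]
and $\EE^*(r)\to0$ as $r\to0$.

Let $\eta:=1/(200(a+1))$, $t_j:=x_N-ar_j$, and $d_j:=\max\{r_j,t_j-b(x',r_j)\}$. For large $j$, Proposition \ref{prop:clear} applies in $B((x',t_j),r_j)$ and gives
\[
b(x',r_{j+1})\ge t_j+r_{j+1}-\eta d_j .
\]
Hence $d_{j+1}\le(a+1)r_j+\eta d_j$, and so $\limsup_jd_j/r_j<9(a+1)$. Then $\eta d_j<r_{j+1}$ for large $j$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:closed}}
By \cite[Theorem 2.56]{AFP}, at $\HH$-a.e.\ $x\in U\setminus\Gamma$ we have $r^{1-N}\mu(B(x,r))\to0$ and $\EE(x,r)\to0$. Suppose that such a point belongs to $K$. The volume bound in \eqref{eq:dens} and the relative isoperimetric inequality give $|B(x,r)\setminus E|=o(r^N)$, so $\theta(x,r)\to0$. Corollary \ref{cor:below} with $a=0$ yields $b(x',r)>x_N$ for some $r>0$, a contradiction. Hence $\HH(K\setminus\Gamma)=0$. In particular, $|K|=0$.

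Write $U\setminus K=U_1\cup U_0$, where $U_i$ is the open subset on which $\chi_E=i$ a.e. The set $U_0$ is stable under upward translations. By Lemma \ref{lem:down}, $U_1$ is stable under downward translations. So every vertical line meets $K$ in a nonempty compact interval, and we let $h_*(x')$ be its lower endpoint. Then $\Omega_{h_*}=U_1$ is open, $h_*$ is lower semicontinuous, and $h_*=h$ a.e. By \eqref{eq:dens}, $K=\partial U_1\cap U$.

Since $J_u\cap U_1=\emptyset$, the set $\Sigma$ does not meet $U_1$, and clearly it does not meet $U_0$. Thus $\Gamma\subset K$, which gives $K=\overline\Gamma\cap U$. The regularity of $u$ in $U_1$ was noted above. Up to $\HH$-null sets, $K\cap E^{(1)}=\Sigma$ and $K\setminus E^{(1)}=\partial^*E$, so $G_{\rm s}(u,h_*)=G(u,h)$. Minimality follows from $G\le G_{\rm s}$. \qed

\subsection{Proof of the decay estimate}\label{sec:decay}
Let $\zeta$ be either a smooth field with compact support in $U\cap\{x_N>0\}$, or of the form $\phi^2(w-a)$, where $\phi\in C_c^\infty(U)$, $a$ is a rigid motion, and $\phi a=0$ in the substrate. Since $w\in L^2_{\rm loc}$, the pair $(u+t\zeta\chi_E,h)$ is admissible for small $|t|$, and its cuts are those of $(u,h)$. Therefore
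\begin{equation}\label{eq:weak}
\int_E\C\big(e(w)+e(u_0)\big):e(\zeta)\,dx=0 .
\end{equation}
The second choice of $\zeta$ and Young's inequality give
\begin{equation}\label{eq:cacc}
\int\phi^2|e(w)|^2\,dx\le C\int_E|\nabla\phi|^2|w-a|^2\,dx+C\int\phi^2\,dx .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Suppose that, for some $\tau$, the statement fails in balls $B(x_j,r_j)$ with $\eps_j\to0$ in place of $\eps_\tau$. We may assume that the same one of the cases (a)--(c) occurs for all $j$. Let $\EE_j:=\EE(x_j,r_j)$. As $\EE(x_j,\tau r_j)\le\tau^{1-N}\EE_j$, we have $r_j/\EE_j\to0$.

\textit{Step 1 (Compactness).} Rescale $B(x_j,r_j)$ to $B_1$, and let $E_j$ and $\mu_j$ be the rescaled set and surface measure. Along a subsequence, $E_j\to H$ in $L^1(B_1)$, where $H$ is $\R^N$ or an open half-space with $0\in\partial H$. By lower semicontinuity of the perimeter and the definition of $\beta_H$, $\mu_j$ tends to zero on compact subsets of $H\cap B_1$. The rescaled substrate is $\{z_N<-d_j\}$, with $d_j\to d\in[0,\infty]$. Let $a_j$ be given by Proposition \ref{prop:korn}, with $a_j=0$ if $d_j\le1/5$, and set
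\[
v_j(z):=\frac{(w-a_j)(x_j+r_jz)}{L(x_j,r_j)}\,\chi_{E_j}(z).
\]
Then $\|e(v_j)\|_{L^2(B_1)}\le1$ and $\|v_j\|_{L^q(B_{1/4})}\le C$. By Theorem \ref{thm:CC}, and since $q>2$, a subsequence converges to some $v$ \emph{strongly} in $L^2(B_{1/4})$, and $e(v_j)\rightharpoonup e(v)$. The limit vanishes outside $H$, and $J_v\cap H$ is negligible. By Korn's inequality, $\|v\|_{H^1(H\cap B_{1/4})}\le C$.

\textit{Step 2 (The limit equation).} After rescaling, the term $e(u_0)$ in \eqref{eq:weak} is of order $(r_j/\EE_j)^{1/2}$. Hence $\int_H\C e(v):e(\zeta)=0$ for all $\zeta\in C_c^\infty(B_{1/4}\cap\{z_N>-d\};\R^N)$. In case (a), $v$ solves the elasticity system in $B_{1/4}\cap\{z_N>-d\}$, and it vanishes in $\{z_N<-d\}$ if $d<1/5$. In case (b), it solves the system in a half-ball with zero traction on the flat face. In case (c), $v=0$. By interior and boundary regularity for constant coefficient systems, $v$ is Lipschitz in $H\cap B_{1/16}$, with a constant independent of $\tau$. Put $c:=v(0)$ if $d>2\tau$, and $c:=0$ otherwise. In all cases $|v-c|\le C\tau$ in $H\cap B_{2\tau}$.

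\textit{Step 3 (Contradiction).} Use \eqref{eq:cacc} with $a=a_j+L(x_j,r_j)c$ and a cut-off function between the radii $\tau r_j$ and $2\tau r_j$. This is allowed, because $a=0$ if $d\le2\tau$, and the cut-off vanishes in the substrate for large $j$ otherwise. The strong convergence gives
\[
\limsup_j\int_{B_\tau}|e(v_j)|^2\,dz\le\frac C{\tau^2}\int_{H\cap B_{2\tau}}|v-c|^2\,dz\le C\tau^N .
\]
Thus $\limsup_j\EE(x_j,\tau r_j)/\EE_j\le C\tau$, with $C$ independent of $\tau$. This is a contradiction if $C_*>C$.
\end{proof}

\section{Partial regularity of the profile}\label{sec:reg}

We iterate the decay of the elastic energy together with the decay of the excess, as is done for the Mumford--Shah functional in \cite[Chapter 8]{AFP} and for optimal design problems in \cite{FJ}. The additional task is to ensure, at each scale, that no groove reaches far below the ball. For a unit vector $\nu$, let
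\[
\ex(y,R;\nu):=R^{1-N}\Big(\int_{\partial^*E\cap B(y,R)}(1-\nu\cdot\nu_E)\,d\HH+2\HH\big(\Sigma\cap B(y,R)\big)\Big).
\]

\begin{proof}[Proof of Theorem \ref{thm:reg}]
For a.e.\ $x_0'\in\omega$, the point $x_0:=(x_0',h(x_0'))$ belongs to $\partial^*E$, and its normal $\nu^0$ satisfies $\nu_N^0>0$. Since $\HH$-null sets have negligible projections, we may also assume that $\EE(x_0,r)+\ex(x_0,r;\nu^0)\to0$ as $r\to0$. It suffices to prove regularity near such a point. Note that $\nu^0=e_N$ if $h(x_0')=0$.

Let $\kappa:=\nu_N^0/2$ and $\lambda:=\kappa/200$. Constants may now depend on $\kappa$. For $y\in K$, we say that a small ball $B(y,R)$ is \emph{confined} if
\[
K\cap\big(D(y',\lambda R)\times\R\big)\subset\{|x_N-y_N|\le R/10\}.
\]

\textit{Step 1 (Initial confinement).} Let $a:=1/\kappa$. The balls $B(x_0\mp are_N,2r)$ lie inside and outside $H_{x_0,\nu^0}$, respectively. For the lower one, this gives $\theta(x_0-are_N,r)\to0$. So Corollary \ref{cor:below} yields $b(x_0',r)>h(x_0')-8ar$ for $r=8^{-j}$ and $j$ large. The upper ball meets $E$ in a set of volume $o(r^N)$. By \eqref{eq:dens}, $|E\cap B(x_0+are_N,r)|=0$ for small $r$, and so $h\le h(x_0')+ar$ a.e.\ in $D(x_0',r)$. Take $R_0:=100ar$. Given any $\delta_0>0$, we conclude that there are arbitrarily small $R_0$ such that, for all $y\in K\cap B(x_0,\lambda R_0)$,
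\begin{equation}\label{eq:start}
B(y,R_0)\text{ is confined}\qquad\text{and}\qquad\ex(y,R_0;\nu^0)+\EE(y,R_0)\le\delta_0 .
\end{equation}

\textit{Step 2 (Flatness).} We claim that for every $\sigma>0$ there is $\delta>0$ such that the conditions
\begin{equation}\label{eq:hyp}
y\in K,\qquad B(y,R)\text{ is confined},\qquad\nu_N\ge\kappa,\qquad\ex(y,R;\nu)+\EE(y,R)\le\delta
\end{equation}
imply
\begin{equation}\label{eq:flat}
\beta_{H_{y,\nu}}(y,R)\le\sigma,\qquad K\cap\big(D(y',\lambda R/2)\times\R\big)\subset\{|(x-y)\cdot\nu|\le\sigma R\}.
\end{equation}
Consider a sequence satisfying \eqref{eq:hyp} with $\delta_j\to0$ and $\nu_j\to\nu$, and rescale it to $B_1$. The measures $\mu_j+\nu_j\cdot D\chi_{E_j}$ are nonnegative, and their mass tends to zero. Along a subsequence, $E_j$ therefore converges in $B_1$ to a set $\{z\cdot\nu<c\}$ with $c\in[-1,1]$, and $\mu_j$ converges weakly$^*$ to its perimeter measure.

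Let $z_j$ be points of the rescaled sets $K_j$ with $|z_j'|\le\lambda/2$. By confinement we may assume that $z_j\to z$, with $|z_N|\le1/10$. By \eqref{eq:dens}, $z\cdot\nu\le c$. Suppose that $z\cdot\nu<c$, and fix $\rho<\lambda/2$ with $\overline{B(z,\rho)}\subset\{z\cdot\nu<c\}$. For large $j$, Proposition \ref{prop:clear} applies to the ball corresponding to $B(z_j,\rho)$, with $d=R_j/5$ and $\eta=\rho/2$. It gives $z_j\notin K_j$, which is absurd. Hence $z\cdot\nu=c$, and the choice $z_j=0$ shows that $c=0$. Finally, $|D\chi_{E_j}(B_1)|\le\HH(D(0,1))$ by the divergence theorem, so $\mu_j(B_1)\le\HH(D(0,1))+\delta_j$. This proves the claim.

\textit{Step 3 (Almost minimality).} Assume \eqref{eq:hyp}, with $\delta$ corresponding to some $\sigma\le\eps_0$. Let $B':=B(y,\lambda R/2)$. We claim that
\begin{equation}\label{eq:am}
\mu(B')\le P(F;B')+CR^{N-1}\EE(y,R)\qquad\text{whenever }F\triangle E\subset\subset B'.
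\end{equation}
The set $F$ need not be a subgraph. Let $g_0:=h+\int_\R(\chi_F-\chi_E)\,dx_N$ be its vertical rearrangement, and let $g:=\min\{g_0^+,M\}$. Then $P(\Omega_g;U)\le P(\Omega_{g_0};U)\le P(F;U)$ by \cite[Lemma 14.7]{Giu}. By confinement, $\Omega_g\triangle E$ is contained in
\[
Z:=\overline{D(y',\lambda R/2)}\times[y_N-R/10,y_N+R/10]\subset B(y,R/6),
\]
and there is no point of $K$ below $Z$. Thus $P(\Omega_g;Z)\le P(F;Z)$. Since $B'\subset Z$, Lemma \ref{lem:comp} with $n=1$ gives \eqref{eq:am}.

\textit{Step 4 (Decay of the excess).} Assume \eqref{eq:hyp} with $\delta$ small, and let $\tau$ be small, both depending on $\kappa$. We claim that there is a unit vector $\nu'$ such that
\begin{equation}\label{eq:exc}
\ex(y,\tau R;\nu')\le C_0\tau^{1/2}\ex(y,R;\nu)+C_\tau\EE(y,R)^{1/2},
\end{equation}
with $C_0$ independent of $\tau$. Write $\ex$ and $\EE$ for the two quantities at scale $R$, and rescale to $y=0$, $R=1$. Let $F$ minimize $P(F;B')+\EE^{1/2}|F\triangle E|$ among the sets that equal $E$ outside $\overline{B_{\lambda/4}}$. By \eqref{eq:am}, $|F\triangle E|\le C\EE^{1/2}$. Moreover, $P(F;B')\le P(E;B')$ and $D\chi_F(B')=D\chi_E(B')$, so $\int_{\partial^*F\cap B'}(1-\nu\cdot\nu_F)\le\ex$.

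In $B_{\lambda/4}$, the set $F$ minimizes the perimeter up to a volume error with constant $\EE^{1/2}$. If $\partial F$ meets $B_{2\tau}$, we apply the regularity theorem \cite[Theorem 26.3]{Mag} at a point of the intersection. It bounds the $C^{0,1/4}$ seminorm of $\nu_F$ nearby by $C(\ex+\EE^{1/2})^{1/2}$. In any case, for some $\nu'$,
\[
\int_{\partial^*F\cap B_{2\tau}}(1-\nu'\cdot\nu_F)\,d\HH\le C\tau^{N-1/2}(\ex+\EE^{1/2}).
\]
Choose $\rho\in(\tau,2\tau)$ such that neither $\mu$ nor $|D\chi_F|$ charges $\partial B_\rho$, and the traces of $E$ and $F$ on $\partial B_\rho$ differ on a set of measure at most $C\EE^{1/2}/\tau$. Then $|D\chi_E(B_\rho)-D\chi_F(B_\rho)|\le C_\tau\EE^{1/2}$. Using \eqref{eq:am} for $(F\cap B_\rho)\cup(E\setminus B_\rho)$, we also get $\mu(B_\rho)\le P(F;B_\rho)+C_\tau\EE^{1/2}$. These three estimates give \eqref{eq:exc}.

\textit{Step 5 (Iteration).} Fix $\tau\le 1/100$ small with $C_0\tau^{1/2}\le1/4$ and $C_*\tau\le1/8$. Then fix $\sigma\le\min\{\eps_\tau/2,\lambda\tau\}$ so small that \eqref{eq:flat} implies $P(E;B(y,\tau R))\ge c(\tau R)^{N-1}$, and let $\delta$ be as in Steps 2--4. Since $\nu_N\ge\kappa$ and $\sigma\le\lambda\tau$, \eqref{eq:flat} also implies that $B(y,\tau R)$ is confined.

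Let $y$ and $R_0$ be as in \eqref{eq:start}, with $R_0\le y_N$ if $h(x_0')>0$, and let $R_k:=\tau^kR_0$. We claim that, for small $\delta_0$, all the balls $B(y,R_k)$ are confined and there are unit vectors $\nu^k$ with
\begin{equation}\label{eq:final}
\EE(y,R_k)\le C_14^{-k}\delta_0,\qquad\ex(y,R_k;\nu^k)\le C_22^{-k}\delta_0^{1/2},\qquad|\nu^k-\nu^0|\le C_3\delta_0^{1/4}.
\end{equation}
Here $C_1,C_2,C_3$ do not depend on $\delta_0$, $y$, or $k$. Suppose that this holds up to the index $k$. If $\delta_0$ is small, then \eqref{eq:hyp} holds at the radii $R_0,\dots,R_k$, and so $B(y,R_{k+1})$ is confined.

If $h(x_0')>0$, case (b) of Proposition \ref{prop:decay} applies at all these radii, and \eqref{eq:iter} gives the first bound for $k+1$. If $h(x_0')=0$, then $\nu^0=e_N$ and $\beta_{H_{y,e_N}}(y,R_i)\le\sigma+CC_3\delta_0^{1/4}\le\eps_\tau$ for $i\le k$. Case (c) applies as long as $y_N\le\eps_\tau R_i$, and case (b) applies once $y_N\ge R_i$. The number of remaining indices is bounded in terms of $\tau$, and at each of them $\EE$ grows at most by the factor $\tau^{1-N}$. So the first bound holds again, with $C_1$ depending only on $\tau$. The second bound follows from \eqref{eq:exc}. The third one follows by summing the estimates
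\[
|\nu^{i+1}-\nu^i|^2\le C_\tau\big(\ex(y,R_i;\nu^i)+\ex(y,R_{i+1};\nu^{i+1})\big),
\]
which come from the lower bound on $P(E;B(y,R_{i+1}))$.

\textit{Step 6 (Conclusion).} By \eqref{eq:am} and \eqref{eq:final}, there is $\alpha\in(0,1/2)$ such that
\[
\mu(B(y,\rho))\le P(F;B(y,\rho))+C\rho^{N-1+2\alpha}\qquad\text{whenever }F\triangle E\subset\subset B(y,\rho),
\]
for all $y\in K$ near $x_0$ and all small $\rho$. Taking $F=E$, we see that $\Sigma$ has density zero at all these points, so it is negligible near $x_0$. Furthermore, $E$ is an almost minimizer of the perimeter near $x_0\in\partial^*E$. By {\sc Tamanini}'s theorem \cite{Tam}, its boundary is a $C^{1,\alpha}$ hypersurface there. Since $\nu^0_N>0$ and the balls $B(x_0,R_k)$ are confined, $K\cap(D(x_0',\rho)\times\R)$ is the graph of a $C^{1,\alpha}$ function for some $\rho>0$. This function is $h_*$.

Assume finally that $0<h_*<M$ near a point of such a disc. By Korn's inequality, $u$ is $H^1$ up to the graph, where it satisfies the traction-free condition. Schauder estimates show that it is $C^{1,\alpha}$ up to the graph. Extending $u$ to a $C^1$ map and using volume-preserving variations of $h_*$, we obtain \eqref{eq:EL} in the weak sense. Alternating Schauder estimates for \eqref{eq:EL} and for the elasticity system gives $C^\infty$ regularity.
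\end{proof}

\section{The Korn--Poincar\'e inequality}\label{sec:korn}

This section proves Proposition \ref{prop:korn}. The only property of the minimizer that we use is \eqref{eq:sub}. We first show that $w$ is close, in any small ball, to finitely many rigid motions, \emph{each of which is attained on a large set}. A chain argument then removes the exceptional set. Let $c_0:=|B_{1/8}|/2$.

\begin{lemma}\label{lem:pieces}
There is $C_K\ge1$ such that for every small ball $B(x,r)$ there are $n\le8^N$ rigid motions $a_i$ and sets $A_i\subset E\cap B(x,r)$ with
\[
|A_i|\ge c_0r^N,\qquad|w-a_i|\le C_KL(x,r)\ \text{ on }A_i,\qquad\Big|E\cap B(x,r/2)\setminus\bigcup_iA_i\Big|\le\frac{c_0}2\Big(\frac r4\Big)^N.
\]
If $\beta_H(x,r)\le1/C_K$ for some $H$, one can take $n=1$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for $C_K=j$ in $B(x_j,r_j)$. Rescale this ball to $B_1$, obtaining $E_j$, $\mu_j$, and $w_j(z):=w(x_j+r_jz)/L(x_j,r_j)$. Then $\|e(w_j)\|_{L^2(B_1)}\le1$ and $\HH(J_{w_j}\cap B_1)\le\mu_j(B_1)\le C$. Along a subsequence, $E_j\to E_\infty$ in $L^1(B_1)$ and $\mu_j\rightharpoonup\mu_\infty$ weakly$^*$. Theorem \ref{thm:CC} provides a partition $(P_i)_i$ and rigid motions $a^i_j$. From \eqref{eq:sub} and $\Lambda r_j\le1$ we get
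\begin{equation}\label{eq:sublim}
\int\varphi\,d\mu_\infty\le\int_{E_\infty}(|\nabla\varphi|+\varphi)\,dz\qquad\text{for all Lipschitz $\varphi\ge0$ with compact support in }B_1 .
\end{equation}

\textit{Step 1 (Interfaces are counted twice).} We show that, for each $i$,
\begin{equation}\label{eq:twice}
\mu_\infty\ge\HH|_{\partial^*E_\infty}+2\HH|_{\partial^*P_i\cap E_\infty^{(1)}}\qquad\text{in }B_1 .
\end{equation}
The slicing argument is the one used for material voids in \cite{BCS,CF}. The two measures on the right are mutually singular, and the bound for the first is the lower semicontinuity of the perimeter. To treat the second, we pass to a subsequence along which each $a^l_j-a^i_j$, $l\ne i$, divided by its norm, converges to a nonzero affine map. Then, for a.e.\ unit vector $\xi$, the functions $f_j:=(w_j-a_j^i)\cdot\xi$ converge a.e.\ in $P_i$, while $|f_j|\to\infty$ a.e.\ outside $P_i$.

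Fix such a $\xi$ and an open set $A\subset\subset B_1$. For $y\in\xi^\perp$, let $n_j(y)$ be the number of points of $\partial^*E_j$, plus twice the number of points of $J_{w_j}\cap E_j^{(1)}$, on $A\cap(y+\R\xi)$. By the area formula, $\int n_j\,dy\le\mu_j(A)$. On a.e.\ line $y+\R\xi$, the function $f_j$ is piecewise $H^1$, with derivative $e(w_j)\xi\cdot\xi$ and jumps in $J_{w_j}$, see \cite{DM}. Let $I_j(y)$ be the squared $L^2$ norm of this derivative, so that $\int I_j\,dy\le1$.

Fix $\delta>0$ and a generic line, and consider a subsequence along which $n_j(y)+\delta I_j(y)$ tends to its lower limit, assumed finite. Let $p$ be a point of $A\cap\partial^*P_i\cap E_\infty^{(1)}$ on the line. There is an arbitrarily short segment around $p$ whose endpoints belong to $E_j$ for large $j$, and such that $f_j$ converges at one endpoint and $|f_j|\to\infty$ at the other. For large $j$ there are two possibilities. If the segment is not essentially contained in $E_j$, it contains two points of $\partial^*E_j$. Otherwise, since $I_j(y)$ is bounded, $f_j$ must jump on it, at a point of $J_{w_j}\cap E_j^{(1)}$. In both cases the segment contributes at least $2$ to $n_j(y)$. Fatou's lemma gives
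\[
2\int_{A\cap\partial^*P_i\cap E_\infty^{(1)}}|\nu_{P_i}\cdot\xi|\,d\HH\le\mu_\infty(\overline A)+\delta .
\]
As $\delta$ and $A$ are arbitrary, the corresponding inequality holds between measures. Taking the supremum over a countable dense set of directions proves \eqref{eq:twice}.

\textit{Step 2 (Each piece is large).} Let $S:=P_i\cap E_\infty$ and let $\eta\in C_c^\infty(B_1)$ be nonnegative. Let $\rho$ be a radial mollifier, positive near the origin, and set $\chi_\eps:=\chi_S*\rho_\eps$. We use $\varphi=\eta\min\{2\chi_\eps,1\}$ in \eqref{eq:sublim}. On $\partial^*S$ we have $\chi_\eps\to1/2$, and so $\varphi\to\eta$. By \eqref{eq:twice}, the lower limit of the left-hand side is at least
\[
\int_{\partial^*S}\eta\,\big(1+\chi_{E_\infty^{(1)}}\big)\,d\HH .
\]
The right-hand side is at most $\int_S(|\nabla\eta|+\eta)+o(1)$ plus
\[
2\int_{E_\infty\cap\{\chi_\eps<1/2\}}\eta|\nabla\chi_\eps|\,dz\le2\int_{\partial^*S}\Big(\int_{E_\infty\cap\{\chi_\eps<1/2\}}\eta(z)\rho_\eps(z-y)\,dz\Big)\,d\HH(y).
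\]
At the scale $\eps$ around $y\in\partial^*S$, the set $\{\chi_\eps<1/2\}$ converges to the half-space complementary to the blow-up of $S$. The inner integral therefore tends to $\eta(y)/2$ if $y\in E_\infty^{(1)}$. It tends to zero if $y\in\partial^*E_\infty$, because $S\subset E_\infty$ and the two sets then have the same blow-up. These two cases cover $\HH$-almost all of $\partial^*S$. By dominated convergence, we are left with
\[
\int_{\partial^*S}\eta\,d\HH\le\int_S(|\nabla\eta|+\eta)\,dz .
\]
So the proof of \eqref{eq:dens} applies to $S$. If $|S\cap B_{1/2}|>0$, using a ball of radius $1/2$ centered at a density point of $S\cap B_{1/2}$, we obtain $|S|\ge|B_{1/8}|=2c_0$.

\textit{Step 3 (Contradiction).} By Step 2, at most $8^N$ of the sets $S_i:=P_i\cap E_\infty$ meet $B_{1/2}$ in positive measure. For these indices, let $A_i^j:=\{z\in S_i\cap E_j\colon|w_j-a_j^i|\le j\}$. Then $|S_i\setminus A_i^j|\to0$. For large $j$ these sets, scaled back, have all the required properties. If moreover $\beta_{H_j}(x_j,r_j)\le1/j$ along the subsequence, then $E_\infty=H\cap B_1$ for a limit $H$, and $\mu_\infty(B_1)\le\HH(\partial H\cap B_1)$. By \eqref{eq:twice}, no $P_i$ has perimeter in the connected open set $H\cap B_1$, so there is exactly one piece. In both cases we reach a contradiction.
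\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:korn}]
Let $\eps_0:=1/C_K$, and let $(A_i,a_i)$ be the pairs given by Lemma \ref{lem:pieces} in $B(x,r)$. Let $y\in B(x,r/4)$ be a density point of $E$, a point of approximate continuity of $w$, and a Lebesgue point of $|e(w)|^2$. For $j\ge2$, set $r_j:=2^{-j}r$ and apply the lemma in $B(y,r_j)$. We call the resulting pairs the $j$-th generation. The first generation consists of the pairs $(A_i,a_i)$.

Let $(A,a)$ belong to the $(j+1)$-th generation, $j\ge2$. Then $A\subset E\cap B(y,r_j/2)$ and $|A|\ge c_0(r_j/2)^N$. At least half of $A$ is covered by the sets of the $j$-th generation. Hence one of its pairs $(A',a')$ satisfies $|A\cap A'|\ge cr_j^N$, and \eqref{eq:affine} gives $|a(y)-a'(y)|\le CL(y,r_j)$. In the same way, since $B(y,r/4)\subset B(x,r/2)$, each rigid motion of the second generation differs at $y$ from some $a_i$ by at most $CL(x,r)$.

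For large $j$, the $j$-th generation is not empty, because $y$ is a density point of $E$. Moreover $L(y,r_j)\to0$. By approximate continuity and \eqref{eq:affine}, the values at $y$ of the rigid motions of the $j$-th generation tend to $w(y)$. Following the chain back to the first generation, we obtain
\[
\min_i|w(y)-a_i(y)|\le CL(x,r)+C\sum_{j\ge2}L(y,r_j)\qquad\text{for a.e.\ }y\in E\cap B(x,r/4).
\]
From the definition of $L$ and Fubini's theorem,
\[
L(y,r_j)^2\le2^{j(N-2)}L(x,r)^2,\qquad r^{-N}\int_{B(x,r/4)}L(y,r_j)^2\,dy\le C4^{-j}L(x,r)^2 .
\]
As $q=2+2/N$, it follows that $r^{-N}\int_{B(x,r/4)}L(y,r_j)^q\,dy\le C2^{-j}L(x,r)^q$. The inequality now follows from Minkowski's inequality.

Finally, if $n=1$ and $x_N\le r/5$, then $w=0$ on a subset of $E\cap B(x,r/4)$ of measure $cr^N$. By Chebyshev's inequality and \eqref{eq:affine}, $|a_1|\le CL(x,r)$ in $B(x,r)$, and we may replace $a_1$ by zero.
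\end{proof}

\appendix
\section{One-sided minimality of the free surface}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
If $(v,g)$ is admissible and $0\le\tilde g\le g$ is in $BV$, then $(v\chi_{\Omega_{\tilde g}},\tilde g)$ is admissible. It has no more elastic energy, and its set of cuts is $\Sigma_{v,g}\cap\Omega_{\tilde g}^{(1)}$. In particular, replacing $g$ by $\min\{g,t\}$ does not increase $G$.

\textit{Step 1 (The volume constraint).} If $\int g\ge m$, then \eqref{eq:pen} follows by truncating $g$ at the level which gives the volume $m$. If $\int g<m$, consider $(v(\cdot-se_N),g+s)$ and truncate it at the height $M$. This increases $G$ by at most $s\int_\omega\C e(u_0):e(u_0)$. The volume $\int\min\{g+s,M\}$ is concave in $s$ and equals $M|\omega|$ for $s=M$. It therefore takes the value $m$ for some $s\le M(m-\int g)/(M|\omega|-m)$. This proves \eqref{eq:pen}.

\textit{Step 2 (Lowering the profile).} It suffices to prove \eqref{eq:sub} for $\varphi\in C_c^\infty(U)$, $\varphi\geq0$. Let $\psi(x):=\int_0^{x_N}\varphi(x',s)\,ds$. For small $t>0$, the diffeomorphism $x\mapsto x-t\psi(x)e_N$ maps $E$ onto the subgraph $E_t$ of $h_t:=h-t\psi(\cdot,h)$, and $0\le h_t\le h$. The volume decreases by at most $t\int_E\varphi$. The first variation formula gives
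\[
P(E_t;U)=P(E;U)-t\int_{\partial^*E}\big(\varphi-(\nu_E)_N\,\nu_E\cdot\nabla\psi\big)\,d\HH+O(t^2).
\]
For $x_N\ge0$ we have
\[
|\nabla\psi(x)|=\Big|\varphi(x',0)e_N+\int_0^{x_N}\nabla\varphi(x',s)\,ds\Big|\le f(x):=\int_{-\infty}^{x_N}|\nabla\varphi(x',s)|\,ds .
\]
Since $(\nu_E)_N\ge0$ and $\int_{\partial^*E}f\,(\nu_E)_N=\int_E\partial_Nf=\int_E|\nabla\varphi|$, we conclude that
\begin{equation}\label{eq:per}
P(E_t;U)\le P(E;U)-t\int_{\partial^*E}\varphi\,d\HH+t\int_E|\nabla\varphi|\,dx+O(t^2).
\end{equation}

\textit{Step 3 (The cuts).} For $g\in BV(\omega)$, let $g^-$ denote the approximate lower limit. The set $\{x_N<g^-(x')\}$ is contained in $\Omega_g^{(1)}$, and the difference is $\HH$-negligible \cite[4.5.9(5)]{Fed}. Note that $h_t^-=h^--t\psi(\cdot,h^-)$. Let
\[
\Sigma_0:=\Sigma\cap\{x_N<h^-\},\qquad T:=\Sigma_0\cap\{x_N\ge h_t^-\}.
\]
Up to negligible sets, $T$ is the part of the cuts that disappears when we pass from $h$ to $h_t$. Each nonempty vertical section $I_{x'}$ of $\Sigma_0$ is a nondegenerate interval in $[0,h^-(x'))$ with upper endpoint $h^-(x')$. If $t\varphi\le1$, the corresponding section of $T$ has length
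\[
\min\{|I_{x'}|,\,t\psi(x',h^-(x'))\}\ge t\int_{I_{x'}}\varphi(x',s)\,ds .
\]
The translation invariance of $\HH$ and Fubini's theorem give, for every measurable $\zeta\ge0$,
\[
\int_{\Sigma_0}\zeta\,d\HH=\int_{\Sigma_0}\frac1{|I_{x'}|}\int_{I_{x'}}\zeta(x',s)\,ds\,d\HH(x).
\]
Using this for $\zeta=\chi_T$ and for $\zeta=t\varphi$, we find $\HH(T)\ge t\int_\Sigma\varphi\,d\HH$. We insert this bound and \eqref{eq:per} in \eqref{eq:pen} for the pair $(u\chi_{E_t},h_t)$. Dividing by $t$ and letting $t\to0$ yields \eqref{eq:sub}.
\end{proof}

\end{document}
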